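\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propo}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{defin}[lem]{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\LL}{{\bf L}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cK}{{\cal K}}
\newcommand{\Wh}{{\rm Wh}}
\newcommand{\Cok}{{\rm Cok}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Top}{{\rm Top}}
\newcommand{\holim}{\mathop{\rm holim}}
\newcommand{\pf}{\medskip\noindent\underline{Proof}\par\nobreak\smallskip}
\newcommand{\pfof}[1]{\medskip\noindent\underline{Proof of #1}\par\nobreak\smallskip}
\newcommand{\fin}{\hfill$\diamond$\medskip}

\begin{document}

\begin{center}
{\large\bf THE PIECEWISE LINEAR TYPE OF EXACT LAGRANGIANS IN COTANGENT BUNDLES}
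\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.3in}

\noindent{\bf Abstract\,:}\, Let $L\subset T^*M$ be a closed exact Lagrangian submanifold, where $M$ is closed of dimension $n$. We prove that the projection $L\to M$ has trivial smooth normal invariant and that, for $n\geq5$, it is homotopic to a PL homeomorphism. It is homotopic to a diffeomorphism if $5\leq n\leq8$, and also if $n\geq 5$, $n\not\equiv1\bmod4$ and $M$ is simply connected. In particular, if $M$ fibers over the circle and $n\geq5$, then $L$ is the PL mapping torus of the same monodromy.

\section{Introduction}

Throughout, $M^n$ is a closed connected smooth manifold, $L\subset T^*M$ is a closed connected exact Lagrangian submanifold, and $p:L\to M$ is the projection. We write $\pi=\pi_1(M)$ and $w_1=w_1(M)$.

Arnold's nearby Lagrangian conjecture predicted that $L$ is Hamiltonian isotopic to the zero section. The recent preprint \cite{OAI} gives a counterexample, in which $L$ is nevertheless diffeomorphic to $M$. Whether $L$ and $M$ are always the same manifold is a separate problem. Here are the main known results about it.\\

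\noindent{\bf Theorem 0}\, {\it
a) If $M$ fibers over the circle and $n\geq3$, then $\pi_1(L)$ has deficiency at most one and is not a non-trivial free product.\\
b) The map $p$ is a simple homotopy equivalence.\\
c) The normal invariant of $p$ in $[M,G/O]$ factors through a map $B(G/O)\to G/O$ and is killed by $2$.\\
d) If $M=S^n$ with $n\geq5$ odd, then $L$ bounds a parallelizable manifold. If $M=S^8$, then $L$ is diffeomorphic to $S^8$.}\\

Part 0.a is the theorem of M.~Damian \cite{Da}. It was superseded by 0.b, which is due to M.~Abouzaid and T.~Kragh \cite{Ab2,Kr,AK}. With Farrell's theorem \cite{Fa}, 0.b shows that $L$ fibers over the circle if $M$ does and $n\geq6$, but it does not identify the fiber. Part 0.c was proved by M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh \cite{AACK}, and by N.~Porcelli and I.~Smith \cite{PS}. For 0.d see \cite{Ab1,EKS,AG}.

Surgery theory places two obstructions between a simple homotopy equivalence and an isomorphism of manifolds. The first is the normal invariant, and the second lies in the Wall group $L^s_{n+1}(\Z\pi,w_1)$. Parts 0.c and 0.d restrict the first one, and we know of no earlier general result on the second. We remove the first obstruction in the smooth category and both in the PL category. No fibration hypothesis is needed.

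\begin{theo}\label{main}
a) The normal invariant of $p$ in $[M,G/O]$ is zero.\\
b) If $n\geq5$, then $p$ is homotopic to a PL homeomorphism.\\
c) If $5\leq n\leq8$, or if $n\geq5$ and $L^s_{n+1}(\Z\pi,w_1)$ is torsion free, then $p$ is homotopic to a diffeomorphism.\\
d) If $n=4$, then $L$ and $M$ are smoothly $s$-cobordant.
\end{theo}

For example, no fake PL torus of dimension $n\geq5$ has an exact Lagrangian embedding in $T^*T^n$. Other consequences are the following.

\begin{coro}\label{coro}
Let $n\geq5$.\\
a) Suppose that $M$ fibers over the circle with fiber $F$. Then $L$ is PL homeomorphic to the mapping torus of the same monodromy, and $L$ fibers smoothly over the circle with fiber PL homeomorphic to $F$. For $n\leq8$ the two smooth fibrations can be taken isomorphic.\\
b) If $M$ is orientable, $\pi\approx\Z$ and $n\equiv0,3\bmod4$, then $L$ is diffeomorphic to $M$.\\
c) If $M$ is simply connected, then $L$ is diffeomorphic to $M$, except possibly when $n\equiv1\bmod4$. In that case $L$ is diffeomorphic to $M$ or to the connected sum of $M$ with the Kervaire sphere.\\
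d) Closed connected $n$-manifolds with symplectomorphic cotangent bundles are PL homeomorphic.
\end{coro}

The optimal statement would be that $p$ is always homotopic to a diffeomorphism. We neither prove nor disprove it. For $n\geq9$, what remains is a smoothing obstruction determined by the class $\kappa$ of \ref{universal} below.

\subsection{Idea of the proof}

Suppose that $L$ has a generating function $f(x,v)$, and consider the difference function $\delta=f(x,v)-f(x,v')$. Since $L$ is embedded, the critical locus of $\delta$ is a single copy of $L$. The involution $v\leftrightarrow v'$ exchanges the sets $\{\delta\leq0\}$ and $\{\delta\geq0\}$, so it turns Lefschetz duality into a symmetric form. Locally over $M$, this form is the intersection form of $M$ at infinity, and that of $L$ near the critical locus. The region in between gives an algebraic cobordism from one to the other. This cobordism is globally trivial, because the region contains no critical point.

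In general $L$ only has a twisted generating function \cite{ACGK}. Its behavior at infinity is classified by a map from $M$ to a space $\cB$, which has finite homotopy groups and is $8$-connected at the prime $2$. The normal invariant is pulled back from a map $\cB\to G/O$ \cite{AACK}. We show, using topological cyclic homology, that this map is trivial. We thus have two null-cobordisms of $p$, one smooth and one algebraic, and both extend over a finite model of $\cB$. Comparing them gives the next theorem, in which
$$A:[M,\Omega(G/\Top)]\to L^s_{n+1}(\Z\pi,w_1)$$
is the surgery obstruction homomorphism.

\begin{theo}\label{universal}
For every $k>n$ there exist a finite complex $B$ with a $k$-connected map $B\to\cB$, a map $t:M\to B$, a class $\kappa\in[B,\Omega(G/\Top)]$, and a smooth normal cobordism $W$ from ${\rm id}_M$ to $p$ whose surgery obstruction is $A(t^*\kappa)$.
\end{theo}

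Several ideas come from elsewhere. Difference functions and their duality are standard in generating family homology \cite{FR}. Our use of the involution is modeled on the $G$-signature theorem. The passage from symmetric to quadratic structures on globally acyclic complexes comes from M.~Weiss \cite{We} and A.~Ranicki \cite{Ra2}. The maps $\rho$ and $\gamma$ of Section 2 are close in spirit to J.~Rognes's map $\Wh\to\Sigma g/o_\oplus$ \cite{Ro1} and to his splitting of the cokernel of $J$ at odd primes \cite{Ro2}. Formula \ref{log} is an analogue of the Oliver--Taylor logarithm \cite{Ol}.

Section 2 recalls the theory of tubes and proves that $\cB\to G/O$ is trivial. Section 3 constructs the algebraic null-cobordism. Section 4 proves \ref{universal}, and then \ref{main} and \ref{coro}.

\section{Tube theory}

\subsection{Twisted generating functions}

We follow \cite{ACGK,AACK}. A {\it tube function} is a $C^1$ function $g:\R^m\to\R$ which is positively homogeneous of degree two, has no critical point outside the origin, and can be deformed through such functions to a non-degenerate quadratic form. The monoid $\cQ$ of non-degenerate quadratic forms acts by direct sum on the space $\cT$ of tube functions. Let $\cB=B(\cT,\cQ)$ be the bar construction.

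A {\it twisted tube} over a compact manifold $B$ consists of a finite ordered open cover $(B_i)$ and of maps $g_i:B_i\to\cT$ and $q_{ij}:B_i\cap B_j\to\cQ$ for $i<j$, such that
$$g_i\oplus q_{ij}=g_j,\qquad q_{ij}\oplus q_{jk}=q_{ik}.$$
Twisted tubes up to concordance are classified by $[B,\cB]$.

Let $m_i$ be the number of variables of $g_i$. Fix an even $N\geq\max m_i$, and write $q_{ij}(v)=\langle A_{ij}v,v\rangle$ with $A_{ij}$ symmetric. The matrices
$$a_{ij}=1_{m_i}\oplus A_{ij}\oplus1_{N-m_j}$$
form a cocycle, which defines a vector bundle $Y\to B$ of rank $N$. Write $u=(u',u'')\in\R^{m_i}\times\R^{N-m_i}$. The maps $u\mapsto(\frac12\nabla g_i(u'),u'')$ glue to a fiber homotopy equivalence from $B\times(\R^N\setminus0)$ to $Y^*\setminus0$. This orients $Y$ and defines a class in $[B,G/O]$. The universal such class is the {\it twisted derivative} $\partial:\cB\to G/O$.

\begin{theo}\label{tgf} {\rm(\cite{ACGK,AACK}; see also \cite{AG})}\\
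a) There exist a twisted tube $(M_i,g_i,q_{ij})$ over $M$ and functions $f_i:M_i\times\R^{m_i}\to\R$ such that $f_i\oplus q_{ij}=f_j$, the fiberwise gradient of $f_i-g_i$ is bounded, and $f_i$ generates $L\cap T^*M_i$. The last condition means that $f_i$ is smooth near its fiberwise critical set, that this set is cut out transversally, and that $(x,v)\mapsto(x,\partial_xf_i)$ maps it diffeomorphically onto $L\cap T^*M_i$.\\
b) There is a homotopy fibration $BO\to\cT_\infty\to\cB$, where $\cT_\infty$ is Waldhausen's space of stable tubes and the first map is the rigid tube map.\\
c) The class $\partial$ is killed by $2$. Its restriction to $\cT_\infty$ factors through the map $\cT_\infty\to BG$ which sends a tube to its underlying sphere.
\end{theo}

Let $\Sp$ be the sphere spectrum and let $\Wh$ be the cofiber of the unit $\iota:\Sp\to K(\Sp)$. The trace ${\rm tr}:K(\Sp)\to THH(\Sp)=\Sp$ is a retraction of $\iota$. The spectrum $\Wh$ is $2$-connected and of finite type. Let $w:BG\to\Omega^\infty\Wh$ be induced by the inclusion $BG=BGL_1(\Sp)\to\Omega^\infty K(\Sp)$.

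\begin{theo}\label{wald}
a) {\rm(\cite{Wa})} The composite $BO\to\cT_\infty\to BG$ is the $J$-map. The fiber of $\cT_\infty\to BG$ is $\cH=\Omega^{\infty+1}\Wh$, and $w$ is null-homotopic on $\cT_\infty$.\\
b) {\rm(\cite{Bo,Ro1})} The induced map of fibers $G/O\to\cH$ is a rational equivalence, and is $8$-connected at the prime $2$.\\
c) {\rm(\cite{Ro2})} The groups $\pi_i\Wh$ have no $7$-torsion for $i\leq9$.
\end{theo}

\begin{lem}\label{conn}
The space $\cB$ is simply connected and has finite homotopy groups. Moreover $H^3(\cB;\Z/2)=H^7(\cB;\Z/28)=H^8(\cB;\Z/2)=0$.
\end{lem}

\pf
We have $\pi_i\cB=\pi_i(\cT_\infty,BO)=\pi_i(\cH,G/O)$. This gives the first assertion and the $2$-primary part of the second. At the prime $7$ and in degrees $\leq7$, both $G/O$ and $\cH$ have a single non-zero homotopy group, namely $\pi_4=\Z_{(7)}$. So $H^7(\cB;\Z/7)=H^7(K(\Z/7^a,4);\Z/7)$ for some $a\geq0$, and this group is zero.\fin

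The rest of the section proves the following result.

\begin{propo}\label{null}
For every finite complex $B$, the map $\partial_*:[B,\cB]\to[B,G/O]$ is trivial.
\end{propo}

Until the end of Section 2, spectra and nilpotent spaces are completed at $2$.

\subsection{A map to real $K$-theory}

We use three facts about the cyclotomic trace $K\to TC$.
\begin{itemize}
\item $TC(\Sp)\simeq\Sp\vee\Sigma{\bf C}P^\infty_{-1}$, where the first summand is the unit and the second has only odd-dimensional cells \cite{BHM,Ro1}.
\item $K(\Z_2)\to TC(\Z_2)$ is a connective cover \cite{HM}.
\item The trace ${\rm tr}$ sends the generator of $\pi_3BSG=\Z/2$ to $\eta^3$ \cite{BW,Sch}.
\end{itemize}

\begin{lem}\label{rho}
There is a map $\rho:\Wh\to\Sigma KO$ such that $\rho w$ is non-zero on $\pi_3BSG$.
\end{lem}

\pf
Let $\ell:K(\Sp)\to K(\Z)\to K(\R)\to KO$ be the linearization, let $e:\Sp\to KO$ be the unit, and put $d=\ell-e\circ{\rm tr}$. Then $d\iota=0$.

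We claim that the complexification of $d$ is null. Choose an embedding of abstract rings $\Z_2\subset{\bf C}$. The complexification of $\ell$ is then the composite
$$K(\Sp)\to K(\Z_2)\to K({\bf C})\to KU.$$
Bounded above spectra are acyclic for mod $2$ $K$-theory, so $K(\Z_2)\to KU$ extends over $TC(\Z_2)$. Hence the complexification of $\ell$ factors through $TC(\Sp)$. So does ${\rm tr}$. Since $KU^0(\Sigma{\bf C}P^\infty_{-1})=0$, a map $TC(\Sp)\to KU$ is determined by its restriction to the unit. This proves the claim.

View $d$ as a map on the summand $\Wh$ of $K(\Sp)$. The cofiber sequence $\Sigma KO\stackrel{\eta}{\to}KO\to KU$ gives $d=\eta\rho$ for some $\rho:\Wh\to\Sigma KO$.

Extend the generator of $\pi_3BSG$ to the Moore space $P=S^3\cup_2e^4$. The map $\ell$ is constant on $BSG$, because $BSG\to BGL_1(\Z)$ is null. So $d|_P=-ef$, where $f:P\to\Sp$ is a stable map extending $\eta^3$.

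Suppose that $ef=0$. Then $e$ extends over the cone of $f$, whose rational cohomology is concentrated in degree $0$. Restricting to $S^0\cup_{\eta^3}e^4$, we find that the real $e$-invariant of $\eta^3$ vanishes. But this invariant is $1/2$ \cite{Ad}. Therefore $d|_P\neq0$, and so $\rho|_P\neq0$. Finally, $\widetilde{KO}^1(P)\to\widetilde{KO}^1(S^3)$ is injective because $\pi_3KO=0$.\fin

\subsection{A logarithm on the Burnside ring}

Let $m\geq2$ be a power of $2$, and let $C_m\subset S^1$ be the cyclic group of order $m$. The Segal--tom Dieck splitting writes $\Sp^{C_m}$ as the sum of its free part $\Sigma^\infty BC_{m+}$ and of $\Sp^{C_m/C_2}$, included by inflation. The free parts of the maps $TC(\Sp)\to\Sp^{C_m}$ assemble to a map
$$TC(\Sp)\to\holim_m\Sigma^\infty BC_{m+}\simeq\Sigma\Sigma^\infty BS^1_+,$$
where the maps in the limit and the equivalence are given by transfers \cite[\S5]{BHM}. Collapsing $BS^1$ to a point, we get a map $K(\Sp)\to\Sigma\Sp$. It vanishes on the unit, so it factors through $\Wh$. Its composite with $w$ is denoted by
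$$\gamma:BSG\to\Omega^\infty\Sigma\Sp.$$

Let $V$ be an elementary abelian $2$-group. By the Segal conjecture \cite{Ca}, $\pi^0(BV)$ is the Burnside ring of $V$ tensored with $\Z_2$. An element $x$ is determined by its {\it marks} $x(H)\in\Z_2$, which count the fixed points of the subgroups $H\subset V$. The group $[BV,SG]$ consists of the elements with $x(1)=1$, and their marks are $2$-adic units. The map $\Omega\gamma$ induces a homomorphism $\Gamma:[BV,SG]\to\pi^0(BV)$.

\begin{lem}\label{log}
Up to a sign which depends only on conventions, for $H$ of rank $r$ we have
$$\Gamma(x)(H)=(1-2^{r-1})\log x(H)+\frac12\sum_{[H:H']=2}\log x(H').$$
Here $\log$ is the $2$-adic logarithm, with $\log(-1)=0$.
\end{lem}

\pf
{\it Step 1: the trace of $x$.} We write $\pi_1^{V\times C_m}$ for the completed equivariant stable stem, which the Segal conjecture identifies with $\pi^{-1}(BV\times BC_m)$. Let $\chi_m(x)$ be the image of $x$ in this group under the trace $K(\Sp)\to\Sp^{C_m}$.

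The action $S^1\times BC_m\to BC_m$ given by the generator of $C_m$ defines an operator $\zeta$ of degree $-1$ on every cohomology theory of $BV\times BC_m$. In stable cohomotopy it sends a finite $(V\times C_m)$-set to the class of its automorphism given by that generator. For a unit $u$ put $D(u)=\zeta(u)u^{-1}$. This is the operator $\zeta$ of the spectrum of units $gl_1\Sp$, so $D(uu')=D(u)+D(u')$. We claim that
\begin{equation}\label{dlog}
2\chi_m(x)=\pm2D(\Nm\,x),
\end{equation}
where $\Nm$ is the multiplicative norm from $V$ to $V\times C_m$.

On $BG$ the $S^1$-invariant trace is the inclusion of the constant loops into the cyclic bar construction $B^{cy}G=\Omega^\infty(S^1_+\wedge gl_1\Sp)$, followed by the multiplication $B^{cy}G\to G$ (see \cite{BHM,Sch}). It is therefore induced by
$$\Sigma gl_1\Sp\simeq(S^1_+\wedge gl_1\Sp)^{hS^1}\to(gl_1\Sp)^{hS^1}.$$
This map is the action on $gl_1\Sp$ of the class $\tau\in\pi^{-1}(BS^1)$ of the invariantly framed circle.

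Over $BC_m$, the classes $\tau$ and $\zeta[C_m]$ both lie in the free part $\pi_1^s(BC_{m+})=\Z/m\oplus\Z/2$. Up to sign they have the same image in $H_1(BC_m)$. Hence $2\tau=\pm2\zeta[C_m]$. The class $[C_m]$ acts on $gl_1\Sp$-cohomology by the transfer, which is the norm, and $\zeta$ commutes with multiplication by $x$. This proves (\ref{dlog}).

{\it Step 2: marks in degree one.} Let $\lambda:\pi_1^{C_m}\to H_1(BC_m)=\Z/m$ be the projection on the free part followed by the Hurewicz map. It kills the inflated classes and the transfers from the trivial group, and $\lambda(\zeta[C_m])=1$.

A unit $v$ of the completed Burnside ring of $C_m$ can be written $v=v_0(1+b[C_m])$, with $v_0$ inflated from $C_m/C_2$. Comparing marks gives $1+bm=v(1)/v(C_2)$. The class $D(v_0)$ is inflated. The inverse of $1+b[C_m]$ has the form $1+b'[C_m]$, and products with $[C_m]$ are transfers from the trivial group. Therefore
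\begin{equation}\label{lam}
\lambda(Dv)=b=\frac1m\Bigl(\frac{v(1)}{v(C_2)}-1\Bigr)\bmod m.
\end{equation}

Let $\varphi:H\to C_2\subset C_m$ be a homomorphism. Let $\Phi$ denote the geometric fixed points of the graph of $\varphi$, with the residual action of $C_m$. This is a ring map which commutes with $\zeta$ and with inflation. For a $V$-set $x$ the norm is ${\rm Map}(C_m,x)$. Counting fixed points, and extending to all $x$ by polynomiality and continuity, we find that $v=\Phi(\Nm\,x)$ satisfies
$$\frac{v(1)}{v(C_2)}=z_\varphi^{m/2},\qquad z_1=x(H),\qquad z_\varphi=\frac{x(\ker\varphi)}{x(H)}\ \ (\varphi\neq1).$$
By (\ref{dlog}) and (\ref{lam}),
\begin{equation}\label{cong}
\lambda\Phi(\chi_m(x))\equiv\pm(z_\varphi^{m/2}-1)/m\pmod{m/2}.
\end{equation}

{\it Step 3: passage to the limit.} Let $y$ be the stable map $BV_+\to BS^1_+$ obtained from $x$ before $BS^1$ is collapsed. By \cite{MSZ}, $y$ is a $\Z_2$-linear combination of $V$-equivariant principal circle bundles over finite $V$-sets. Let $y(H,\varphi)\in\Z_2$ count the $H$-invariant circles on which $H$ acts through $\varphi$. Then $\Gamma(x)(H)=\sum_\varphi y(H,\varphi)$.

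Modulo inflated classes, $\chi_m(x)$ is the transfer of $y$. This transfer is the total space of the circle bundle, viewed as a framed $(V\times C_m)$-manifold. The fixed set of the graph of $\varphi$ consists of $y(H,\varphi)$ circles rotated by $C_m$. So $\lambda\Phi(\chi_m(x))\equiv\pm y(H,\varphi)\bmod m$.

Letting $m\to\infty$ in (\ref{cong}) gives $y(H,\varphi)=\pm\frac12\log z_\varphi$. It remains to sum over the $2^r$ homomorphisms $\varphi$.\fin

\subsection{The cokernel of $J$}

Let $j$ be the fiber of $\psi^3-1:ko\to bspin$. It is an $E_\infty$ ring spectrum. Let $c$ be the fiber of the unit $\Sp\to j$, and put $\Cok=\Omega^\infty c$. Let $B\Cok$ be the fiber of $BSG\to BSL_1(j)$. Its loop space is identified with $\Cok$ by $a\mapsto1+a$. We use the following classical facts \cite[Ch.~V and VIII]{May}, \cite{HS}.
\begin{itemize}
\item[(J1)] The map $\Omega^\infty\Sp\to\Omega^\infty j$ has a section, and $\Cok$ is $5$-connected.
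\item[(J2)] The map $\Cok\to SG\to G/O$ and a suitable map $BSO\to G/O$ together give an equivalence $\Cok\times BSO\simeq G/O$.
\item[(J3)] $\Cok$ is acyclic for mod $2$ $K$-theory.
\end{itemize}
By the bar spectral sequence, $B\Cok$ is acyclic too. It is also $6$-connected. Hence the spaces of pointed maps from $B\Cok$ to $BBSO$, $\Omega^\infty\Sigma ko$, $\Omega^\infty\Sigma bspin$ and $\Omega^\infty\Sigma j$ are contractible.

\begin{lem}\label{cok}
A map $f:P\to B\Cok$ is null-homotopic as soon as $\gamma f$ is.
\end{lem}

\pf
By the preceding remark, the restriction of $\gamma$ to $B\Cok$ lifts to a map $\tilde\gamma:B\Cok\to\Omega^\infty\Sigma c$. We first show that $\tilde\gamma$ is an equivalence.

By (J1), $I=[BV,\Cok]$ is the kernel of $\pi^0(BV)\to j^0(BV)$, so it is an ideal. The map $\Omega\tilde\gamma$ induces $\Gamma:1+I\to I$. List the subgroups $H_1,H_2,\ldots$ of $V$ by non-decreasing rank. Let $I_i\subset I$ consist of the elements whose marks vanish at $H_1,\ldots,H_{i-1}$. The marks at $H_i$ of the elements of $I_i$ form an ideal ${\mathfrak a}_i\subset\Z_2$.

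If $H_i$ has rank at most one, then ${\mathfrak a}_i=0$. Indeed, an element of $I$ maps to zero in $KU^0(BV)$, so its permutation character vanishes.

If $H=H_i$ has rank at least two, then ${\mathfrak a}_i\subset4\Z_2$. Otherwise $2\in{\mathfrak a}_i$, and restriction gives an element $a\in[BH,\Cok]$ with mark $2$ at $H$ and mark $0$ at all proper subgroups. Then $1-a$ has the marks $H'\mapsto(-1)^{[H:H']}$. It is thus the equivariant degree of the map $-1$ on the regular representation of $H$. So it comes from $[BH,SO]$ and vanishes in $[BH,G/O]$. By (J2) this forces $a=0$, a contradiction.

By \ref{log}, $\Gamma$ maps $1+I_i$ to $I_i$. On marks at $H_i$ it induces $\pm(1-2^{r-1})\log:1+{\mathfrak a}_i\to{\mathfrak a}_i$, which is onto by the last two paragraphs. Since $\Gamma$ is a homomorphism and the filtration is finite, $\Gamma:1+I\to I$ is onto.

The space $\Cok$ is a retract of $\Omega^\infty_0\Sp$, whose mod $2$ cohomology is that of the infinite symmetric group. So $H^*(\Cok;\Z/2)$ is detected by maps from the spaces $BV$ \cite{Qu}. Every such map factors through $\Omega\tilde\gamma$, hence $\Omega\tilde\gamma$ is injective on $H^*(\Cok;\Z/2)$. This cohomology is finite in each degree, so the induced map is bijective. Therefore $\tilde\gamma$ is an equivalence.

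Now consider the fiber sequence
$$\Omega^\infty\Sp\to\Omega^\infty j\to\Omega^\infty\Sigma c\to\Omega^\infty\Sigma\Sp.$$
If $\gamma f$ is null, then $\tilde\gamma f$ factors through the middle arrow. That arrow is null by (J1).\fin

\subsection{Proof of \ref{null}}

We first recall that a self-map of $BSO$ which is non-zero on $\pi_2$ is an equivalence. On the indecomposables of mod $2$ cohomology it multiplies $w_{k+1}$ by some $b_k\in\Z/2$, and $b_1=1$. Wu's formula $Sq^iw_{k+1}\equiv\binom ki w_{k+i+1}$ gives $b_{2k}=b_k$ for all $k$, and $b_{k+1}=b_k$ for odd $k$. So all the $b_k$ are equal to $1$.

Let $\widetilde\cT$ be the universal cover of $\cT_\infty$. It maps to $BSG$, and there is a fibration $BSO\to\widetilde\cT\to\cB$.

Since $\Wh$ is $2$-connected, \ref{rho} gives a map $\rho w:BSG\to BBSO$ which is non-zero on $\pi_3$. The space of pointed maps $B\Cok\to BBSO$ is contractible. By Zabrodsky's lemma, $\rho w$ therefore factors through a map $\bar\rho:BSL_1(j)\to BBSO$. Let $E$ be the fiber of $\bar\rho$. By \ref{wald}.a, the map $\widetilde\cT\to BSL_1(j)$ lifts to a map $r:\widetilde\cT\to E$.

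The composite $BSO\to\widetilde\cT\to E$ is a map over $BSL_1(j)$. The fiber of its target is $BSO$. The fiber $F$ of its source lies in a fibration $\Cok\to G/O\to F$, so $F\simeq BSO$ by (J2). The induced map $F\to BSO$ is non-zero on $\pi_2$, because its composite with the boundary map $\pi_3BSL_1(j)\to\pi_2F$ is $\bar\rho_*$. It is thus an equivalence, and so is $BSO\to E$.

It follows that the fiber $\cT'$ of $r$ maps to $\cB$ by an equivalence. By construction, the map $\cT'\to BSG$ lifts to $B\Cok$. Its composite with $\gamma$ is null by \ref{wald}.a. So $\cT'\to BSG$ is null, by \ref{cok}. Now \ref{tgf}.c shows that $\partial$ is null after completion at $2$.

Return to uncompleted spaces. For a finite complex $B$, a class in the image of $\partial_*$ is killed by $2$ and vanishes in $[B,G/O]\otimes\Z_2$. It is therefore zero.\fin

\section{The difference complex}

Let $B$ be a compact connected manifold, possibly with boundary. Let $Y\to B$ be an oriented Euclidean vector bundle of even rank $N$, and put $E=\R^N\oplus Y$. Points of the fibers are written $e=(u,y)$, and $T(u,y)=(u,-y)$. Let $X\subset E$ be the disc bundle of some radius and let $S\subset X$ be its sphere bundle. We write $\nabla$ for the fiberwise gradient.

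\begin{defin}
An {\rm odd family} is a smooth function $\delta:X\to\R$ with $\delta T=-\delta$ which satisfies the following conditions, where $\partial_\pm X=S\cap\{\pm\delta\geq0\}$.\\
{\rm(O1)} If $e\in S$ and $\nabla\delta(e)=\lambda e$, then $\lambda\delta(e)>0$.\\
{\rm(O2)} Each fiber of $(X,\partial_-X)$ has the homology of $(D^N,S^{N-1})$.\\
{\rm(O3)} On each fiber, the map $s(u)=\nabla_y\delta(u,0)\in Y$ has degree $\pm1$.
\end{defin}

By (O1), $0$ is a regular value of $\delta$ on each fiber of $S$, and $s$ does not vanish on the boundary sphere. Put
$$\Sigma=\{(u,0)\in X:s(u)=0\}.$$
The family is {\it regular} over a submanifold $B'\subset B$ if $s|_{B'}$ is transverse to zero and $0$ is a regular value of $\delta$ on $X|_{B'}\setminus\Sigma$. If it is regular over all the simplices of a smooth triangulation of $B$, then $\Sigma\to B$ is a normal map of degree one transverse to the simplices. It has a quadratic kernel $\cK$, in the sense recalled in \S3.1. This section is devoted to the following theorem.

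\begin{theo}\label{cobordism}
Let $\delta$ be an odd family which is regular over all the simplices of a smooth triangulation of $B$. Suppose that the projection $\{\delta\geq0\}\to B$ is an isomorphism in mod $2$ \v Cech cohomology. Then:\\
a) $\cK$ has a quadratic null-cobordism $\Lambda$.\\
b) One can choose $\Lambda$ with the following property. Let $M\subset B$ be a closed connected submanifold which is a subcomplex, and suppose that the function $\delta$ on the total space $X|_M$ has no critical point outside $\Sigma$. Then the assembly of $\Lambda$ over $M$ is acyclic, with zero Whitehead torsion.
\end{theo}

\noindent\underline{Plan of the proof of \ref{cobordism}}\par\smallskip
After recalling the algebraic language in \S3.1, we construct a symmetric null-cobordism in \S3.2. We refine it to a quadratic one in \S3.3, and we prove b) in \S3.4.

\subsection{Preliminary results}

The material here comes from \cite{Ra1}, \cite[\S\S11--18, Appendices A and C]{Ra2} and \cite{LM}.

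A {\it complex over} a finite regular cell complex $P$ is a functor $\alpha\mapsto\cC_\alpha$ from the poset of cells to perfect complexes of abelian groups. Put
$$Q^s(\cC)=\holim_\alpha(\cC_\alpha\otimes\cC_\alpha)^{hC_2},\qquad Q^q(\cC)=\holim_\alpha(\cC_\alpha\otimes\cC_\alpha)_{hC_2}.$$
A $k$-dimensional {\it symmetric} or {\it quadratic structure} is a $k$-cycle of $Q^s(\cC)$ or $Q^q(\cC)$. Concretely, it gives a chain of degree $k+\dim\alpha$ for each oriented cell $\alpha$, compatibly with boundaries. The norm map $Q^q\to Q^s$ symmetrizes a quadratic structure. A structure is {\it Poincar\'e} if it makes each $(\cC_\alpha,\cC_{\partial\alpha})$ a Poincar\'e pair. For a quadratic structure this is a condition on the symmetrization.

A {\it null-cobordism} of $\cK$ is a Poincar\'e complex over $P\times[0,1]$ which is acyclic over $P\times0$ and equal to $\cK$ over $P\times1$. Writing $\Lambda_\sigma$ for its value on $\sigma\times[0,1]$, it amounts to a map $\cK\to\Lambda$ and a null-homotopy of the image of the structure of $\cK$, subject to duality. We use three facts.
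\begin{itemize}
\item[(P1)] Let $P$ be connected and let $\underline\Z$ be the constant complex, so that $H_0Q^s(\underline\Z)=\Z$. Let $\cC$ be a $0$-dimensional symmetric Poincar\'e complex, and let $\cC\to\underline\Z$ be a map of degree one, that is, a map sending the structure to $1$. The dual map is then a section, and $\cC$ is the orthogonal sum of $\underline\Z$ and of a Poincar\'e complex, called the {\it kernel}.
\item[(P2)] Let $\Sigma\to B$ be a normal map of degree one transverse to the simplices. The kernel of the complex $\sigma\mapsto C_*(\Sigma|_\sigma)$ is the symmetrization of a quadratic Poincar\'e complex $\cK$. A normal cobordism to the identity gives a quadratic null-cobordism of $\cK$.
\item[(P3)] The cobordism group of $1$-dimensional quadratic Poincar\'e complexes over $P$ is $[P,\Omega(G/\Top)]$, naturally in subcomplexes. If $P=M$, gluing the pieces over the universal cover of $M$ gives a based Poincar\'e complex over $\Z\pi$, called the {\it assembly}. Assembly induces the homomorphism $A$. It also takes the quadratic kernel of a normal cobordism over $M$ to the usual surgery kernel.
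\end{itemize}
Since the Whitehead group of the trivial group is zero, an equivalence of complexes over $M$ assembles to a simple equivalence.

\subsection{The symmetric null-cobordism}

Since $\delta$ vanishes for $y=0$, we can write
$$\delta=\langle a,y\rangle,\qquad a(u,y)=\int_0^1\nabla_y\delta(u,ty)\,dt.$$
The map $a$ is $T$-invariant and $a(u,0)=s(u)$. The section $(a,y)$ of $Y\oplus Y$ vanishes exactly on $\Sigma$, and it does so transversally over each simplex. For small $\epsilon$ put
$$X_\Sigma=\{|a|^2+|y|^2\leq\epsilon^2\}.$$
Over a simplex $\sigma$, once $Y$ is trivialized, the map $(a,y)$ makes $X_\Sigma|_\sigma$ a trivial bundle over a $2N$-disc with fiber $\Sigma|_\sigma$. Define
$$\partial_\pm X_\Sigma=\{|a|^2+|y|^2=\epsilon^2,\ \pm\delta\geq0\},\qquad X_\pm=\{|a|^2+|y|^2\geq\epsilon^2,\ \pm\delta\geq0\},$$
and $X_0=X_+\cap X_-$. By regularity, all these sets are manifolds with corners over each simplex.

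Let $Z=X\times[0,1]$ and $\partial_\pm Z=(\partial_\pm X\times[0,1])\cup(X_\pm\times1)$. To each cell $\alpha$ of $B\times[0,1]$ we attach a triple $(Z_\alpha,\partial_+Z_\alpha,\partial_-Z_\alpha)$. It is the part over $\sigma$ of
$$\begin{array}{ll}
(X,\partial_+X,\partial_-X)\times0&\mbox{if }\alpha=\sigma\times0,\\
(Z,\partial_+Z,\partial_-Z)&\mbox{if }\alpha=\sigma\times[0,1],\\
(X_\Sigma,\partial_+X_\Sigma,\partial_-X_\Sigma)\times1&\mbox{if }\alpha=\sigma\times1.
\end{array}$$
Then $Z_\alpha$ is a compact manifold of dimension $2N+\dim\alpha$, oriented by an orientation of $\alpha$. Its boundary is the union of $\partial_+Z_\alpha$, $\partial_-Z_\alpha$ and the $Z_\beta$ for the proper faces $\beta$ of $\alpha$. The involution $T$ exchanges $\partial_+$ and $\partial_-$. It preserves orientations, since $N$ is even. Put
$$\cC_\alpha=C_*(Z_\alpha,\partial_-Z_\alpha)[-N],$$
where $[-N]$ lowers degrees by $N$.

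\begin{lem}\label{sym}
The complex $\cC$ has a $0$-dimensional symmetric Poincar\'e structure.
\end{lem}

\pf
The fundamental classes form a $T$-invariant class of degree $2N$ in the complex $\holim_\alpha C_*(Z_\alpha,\partial_+Z_\alpha\cup\partial_-Z_\alpha)$. This complex has no homology in higher degrees, so the class lifts uniquely to the homotopy fixed points of $T$.

The map $z\mapsto(z,Tz)$ sends $(Z_\alpha,\partial_+Z_\alpha\cup\partial_-Z_\alpha)$ to the square of the pair $(Z_\alpha,\partial_-Z_\alpha)$, and it intertwines $T$ with the exchange of the factors. The image of the fundamental class is a symmetric structure of dimension $2N$. As $N$ is even, the shift turns it into a symmetric structure of dimension $0$. Its duality map is Lefschetz duality for $(Z_\alpha,\partial_+Z_\alpha,\partial_-Z_\alpha)$ followed by $T$, so it is an equivalence.\fin

\begin{lem}\label{symnull}
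The symmetrization of $\cK$ has a symmetric null-cobordism $\Lambda$ such that, naturally in $\sigma$,
\begin{equation}\label{Lambda}
\Lambda_\sigma\simeq C_*(X_-|_\sigma,\partial_-X|_\sigma)[1-N].
\end{equation}
\end{lem}

\pf
The inclusion of $\partial_-Z\cap\{\delta<0\}$ in $\partial_-Z$ is a homotopy equivalence, and $y\neq0$ where $\delta<0$. So the Thom class of $Y$ pulls back under $y$ to a class $\theta\in H^N(Z,\partial_-Z)$. The cap product with a cocycle representing $\theta$ gives maps
$$\cC_\alpha\to C_*(Z_\alpha)\to\Z.$$

Consider the cells $\alpha=\sigma\times1$. There $\delta=\langle a,y\rangle$, and $\theta$ is the Thom class of the negative bundle of this quadratic form. So the first map is an equivalence onto $C_*(X_\Sigma|_\sigma)\simeq C_*(\Sigma|_\sigma)$. The last equivalence is $T$-equivariant, with $T$ acting trivially on $\Sigma$.

We identify the image of the symmetric structure over these cells. Let $\Theta$ be the pull-back of the equivariant cocycle $\theta\otimes\theta$ under $z\mapsto(z,Tz)$. By naturality of the cap product, the image is obtained by capping the fundamental class with $\Theta$ and then applying $z\mapsto(z,Tz)$. On $\Sigma$ this last map is the diagonal. The class underlying $\Theta$ is $\theta\cup T^*\theta$, which is the Thom class of $Y\oplus Y$ up to sign. The cap product is therefore $\pm[\Sigma]$, and its equivariant lift is unique, as in \ref{sym}. After changing the orientation of $Z$ if necessary, $\cC$ restricts over $B\times1$ to the standard symmetric complex of $\Sigma\to B$.

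The degree of $\cC\to\underline\Z$ can be computed over $B\times1$, where it is one. By (P1), $\cC=\underline\Z\oplus\Lambda$, and over $B\times1$ the summand $\Lambda$ is the symmetric kernel of $\Sigma\to B$. Over $B\times0$ the homology of $\cC_\alpha$ is $\Z$ by (O2), so $\Lambda$ is acyclic there. Thus $\Lambda$ is a null-cobordism.

It also follows that $\Lambda_\sigma$ is the cone of $\cC_{\sigma\times0}\to\cC_{\sigma\times[0,1]}$. This map is a shift of $C_*(X,\partial_-X)\to C_*(X,X_-)$, taken over $\sigma$, which gives (\ref{Lambda}).\fin

\subsection{The quadratic refinement}

\pfof{\ref{cobordism}.a}
We first show that $H=\holim_\sigma\Lambda_\sigma$ is acyclic modulo $2$. We use $\Z/2$ coefficients in this computation.

Filter $H$ by the simplices of $B$. The contribution of a simplex $\tau$ is the relative complex $\Lambda_\tau/\Lambda_{\partial\tau}$, tensored with the compactly supported cochains of the open star of $\tau$. The star is acyclic for these cochains if $\tau\subset\partial B$. Otherwise it has a single class, in degree $\dim B$. By (\ref{Lambda}), summing over the top simplices therefore identifies $H$, up to a shift, with
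$$C_*(X_-,\ \partial_-X\cup X_-|_{\partial B}).$$
Lefschetz duality on $X_-$ and excision identify its homology with
$$H^*(X_-,X_0\cup\partial_-X_\Sigma)=H^*(X,X_+\cup X_\Sigma).$$
Both $X_\Sigma$ and $X_\Sigma\cap\{\delta\geq0\}$ retract by deformation onto $\Sigma$. So the last group is $H^*(X,\{\delta\geq0\})$, and this vanishes by hypothesis.

The cofiber of $Q^q(\Lambda)\to Q^s(\Lambda)$ is $\holim_\sigma(\Lambda_\sigma\otimes\Lambda_\sigma)^{tC_2}$. The functor $C\mapsto(C\otimes C)^{tC_2}$ is exact, because its cross terms are induced and have no Tate cohomology. It therefore commutes with finite homotopy limits, and the cofiber is $(H\otimes H)^{tC_2}$. This is zero, since $2$ acts invertibly on $H$.

Thus $Q^q(\Lambda)\to Q^s(\Lambda)$ is an equivalence. The quadratic structure of $\cK$ maps to a cycle of $Q^q(\Lambda)$, and \ref{symnull} gives a null-homotopy of the symmetrization of this cycle. That null-homotopy lifts to $Q^q(\Lambda)$. The lift is Poincar\'e because its symmetrization is.\fin

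\subsection{Families without other critical points}

\pfof{\ref{cobordism}.b}
We restrict everything to $M$. By (\ref{Lambda}), the assembly of $\Lambda$ is simply equivalent to a shift of the chain complex of $(X_-,\partial_-X)$ with coefficients in $\Z\pi_1(M)$. It suffices to show that $\partial_-X\subset X_-$ is a simple homotopy equivalence.

We construct a vector field $v$ on $X_-$ with $d\delta(v)<0$, which points strictly out of $X_-$ along $\partial_-X$ and strictly into $X_-$ along $X_0$ and $\partial_-X_\Sigma$. These conditions are open and convex, so it is enough to satisfy them at each point.

By hypothesis $d\delta\neq0$ on $X_-$. Along $X_0$, the inequality $d\delta(v)<0$ already says that $v$ points inwards. At a point of $\partial_-X$, the conditions can be met unless $d\delta$ is a non-negative multiple of $d|e|^2$. This is excluded by (O1), since $\delta\leq0$ there. At a point of $\partial_-X_\Sigma$, they can be met unless $d\langle a,y\rangle$ is a non-negative multiple of $d(|a|^2+|y|^2)$. That would force $a=y\neq0$, hence $\delta>0$. So $v$ exists.

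As $X_-$ is compact and $d\delta(v)<0$, every trajectory enters through $X_0\cup\partial_-X_\Sigma$ and leaves through $\partial_-X$ in finite time. The flow identifies $X_-$ with $\partial_-X\times[0,1]$, pinched along the boundary of $\partial_-X$. This collapses onto $\partial_-X$.\fin

\section{The difference complex and the surgery obstruction}

\subsection{Proof of \ref{universal}}

{\it Step 1: the difference function of $L$.} Take the data of \ref{tgf}.a and the bundle $Y\to M$ of \S2.1. On $M_i\times\R^N\times\R^N$ put
$$\delta_i(x,u,y)=\tfrac14\bigl(f_i(x,u'+y')-f_i(x,u'-y')\bigr)+\langle u'',y''\rangle.$$
Since $\frac14(q_{ij}(u+y)-q_{ij}(u-y))=\langle u,A_{ij}y\rangle$, we have $\delta_j(x,u,y)=\delta_i(x,u,a_{ij}y)$. So the $\delta_i$ define a function $\delta$ on $E=\R^N\oplus Y$, odd in $y$. Choose a metric on $Y$.

The same formula, with $g_i$ in place of $f_i$, defines an odd function $h$ on $E$. It is fiberwise homogeneous of degree two and has no fiberwise critical point outside the zero section. The gradient $\nabla(\delta-h)$ is bounded.

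In the chart $i$ we have $s(u)=(\frac12\nabla f_i(u'),u'')$. Hence $s$ is transverse to zero, and $\Sigma\to M$ is the map $p:L\to M$. At a critical point of $\delta$ on the total space $E$ we have $u''=y''=0$. Moreover $u'+y'$ and $u'-y'$ are fiberwise critical points of $f_i$ with the same $\partial_xf_i$. Since $L$ is embedded, they coincide. Thus
\begin{equation}\label{crit}
{\rm Crit}(\delta)=\Sigma.
\end{equation}

Replace $h$ by a smooth odd approximation, fiberwise $C^1$-close on the unit sphere bundle and extended by homogeneity. Then replace $\delta$ by $\delta+\beta(|e|/R_1)(h-\delta)$, where $\beta$ increases from $0$ to $1$ on $[1,2]$ and $R_1$ is large. Where $|e|\geq R_1$, the new gradient differs from $\nabla h$ by a small multiple of $|e|$, so no fiberwise critical point is created. Finally smooth $\delta$ away from its fiberwise critical points, keeping it odd. Now $\delta$ is smooth, it equals $h$ outside a compact set, and $\Sigma$ and (\ref{crit}) are unchanged.

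On a large disc bundle, $\delta$ is an odd family. Condition (O1) follows from Euler's identity $\langle\nabla h,e\rangle=2h$. Conditions (O2) and (O3) follow by deforming a tube function to a quadratic form.

\medskip
{\it Step 2: extension to a model of $\cB$.} By \ref{conn}, there is a $k$-connected map from a finite complex to $\cB$. Replace this complex by the boundary of a regular neighborhood of it in a Euclidean space of large dimension. We get a closed connected manifold $B$ with a $k$-connected map $B\to\cB$. The classifying map of the twisted tube of $L$ lifts, up to homotopy, to an embedding $t:M\to B$.

The map $B\to\cB$ classifies a twisted tube over $B$, whose restriction to $M$ is concordant to the given one. The construction of $(Y,h)$ applies to this twisted tube and to the concordance, provided that $N$ was chosen large enough. Insert the concordance along the radii of a tubular neighborhood of $M$, and smooth. This extends $(Y,h)$ from $M$ to $B$.

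Extend $\delta-h$ to an odd function with compact support. We get a function $\delta$ over $B$ which extends the previous one and equals $h$ for $|e|\geq R_0$, for some $R_0$. The class in $[B,G/O]$ defined by $Y$ and by $s$ at infinity is the pull-back of $\partial$. By \ref{null} it is zero.

\medskip
{\it Step 3: adding linear terms.} The family over $B$ need not satisfy the hypothesis of \ref{cobordism}, so we enlarge the base once more. Choose $r_0$ such that $|\delta|\leq r_0|y|$ for $|e|\leq R_0$. For $r\in(r_0,2r_0)$, let $\hat B\subset Y$ be the disc bundle of radius $r$. Pull $E$ back to $\hat B$ and put
$$\hat\delta(\xi;u,y)=\delta(u,y)-\langle\xi,y\rangle,\qquad\xi\in\hat B.$$
We consider $\hat\delta$ on the disc bundle of radius $R$, where $R$ is large compared to $r_0$ and $R_0$. On the sphere bundle it is a small perturbation of $h$, so it is an odd family. Over $M\subset B\subset\hat B$ it is the family of Step 1.

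The section $\hat s=s-\xi$ is transverse to zero. At a critical point of $\hat\delta$, differentiating in $\xi$ gives $y=0$, and differentiating in $y$ then gives $\hat s=0$. So $\hat\delta$ is regular over $\hat B$. By Sard's theorem it is regular over $\partial\hat B$ for almost every $r$, and by (\ref{crit}) it is regular over $M$.

Triangulate $\hat B$ with $M$ and $\partial\hat B$ as subcomplexes. Regularity over a simplex is a transversality condition between that simplex and the projections of $\hat\Sigma=\hat s^{-1}(0)$ and of $\hat\delta^{-1}(0)\setminus\hat\Sigma$. After moving the triangulation by a generic small diffeomorphism preserving $M$ and $\partial\hat B$, it holds for all the simplices.

Consider the map $(\xi;e)\mapsto e$ on the set $\{\hat\delta\geq0\}$. Its fibers are compact and convex, and its image is
$$P=\{e\in E:|e|\leq R,\ \delta(e)+r|y|\geq0\}.$$
The set $P$ contains the disc bundle of radius $R_0$. Outside that disc bundle $\delta$ is homogeneous of degree two, while $r|y|$ is non-negative and homogeneous of degree one. So every fiber of $P\to B$ is star-shaped about the origin. By the Vietoris--Begle theorem, $\{\hat\delta\geq0\}\to P\to B$ are isomorphisms in \v Cech cohomology. As $\hat B\simeq B$, the hypothesis of \ref{cobordism} is satisfied.

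\medskip
{\it Step 4: comparison of the two null-cobordisms.} Let $\cK$ be the quadratic kernel of $\hat\Sigma\to\hat B$, and let $\Lambda$ be the null-cobordism given by \ref{cobordism}.

The normal invariant of $\hat\Sigma\to\hat B$ is the class of $(Y,\hat s)$, which is zero by Step 2. So there is a smooth normal cobordism $\hat W$ from the identity of $\hat B$ to this map. We take it transverse to the simplices. Its part $W$ over $M$ is a smooth normal cobordism from ${\rm id}_M$ to $p$.

By (P2), the kernel of $\hat W$ is a second quadratic null-cobordism of $\cK$. Glue it to $\Lambda$ along $\cK$. The result is a $1$-dimensional quadratic Poincar\'e complex over $\hat B$, and by (P3) it defines a class
$$\kappa\in[\hat B,\Omega(G/\Top)]=[B,\Omega(G/\Top)].$$

The element $A(t^*\kappa)$ is represented by the union of the surgery kernel of $W$ and of the assembly of $\Lambda$ over $M$, glued along the surgery kernel of $p$. The kernel of $p$ is acyclic with zero torsion, by Theorem 0.b. The same is true of the assembly of $\Lambda$, by (\ref{crit}) and \ref{cobordism}.b. The union is therefore simply equivalent, as a quadratic complex, to the kernel of $W$. Hence $A(t^*\kappa)$ is the surgery obstruction of $W$.\fin

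\subsection{Proof of the main results}

\pfof{\ref{main}}
Apply \ref{universal} with $k>\max(n,8)+1$. The existence of $W$ proves a). From now on $n\geq4$.

Suppose that $t^*\kappa$ lifts to $[M,\Omega(G/O)]$. There is then a smooth normal map to $M\times[0,1]$, which is a diffeomorphism over the boundary and has surgery obstruction $-A(t^*\kappa)$. Gluing it to $W$ gives a normal cobordism from ${\rm id}_M$ to $p$ with zero obstruction. Its dimension is at least five, so surgery turns it into a smooth $s$-cobordism over $M$ \cite{Wall}. For $n\geq5$, the $s$-cobordism theorem then shows that $p$ is homotopic to a diffeomorphism. The same argument works in the PL category if $t^*\kappa$ lifts to $[M,\Omega(G/PL)]$.

The obstruction to lifting $\kappa$ to $\Omega(G/PL)$ is a map from $B$ to $\Top/PL=K(\Z/2,3)$ \cite{KS}. It vanishes by \ref{conn}. This proves b).

The obstruction to lifting $\kappa$ to $\Omega(G/O)$ is a map $B\to\Top/O$. In degrees $\leq8$ the non-zero homotopy groups of $\Top/O$ are $\pi_3=\Z/2$, $\pi_7=\Z/28$ and $\pi_8=\Z/2$. By \ref{conn}, this map is null on the $8$-skeleton of $B$. So $t^*\kappa$ lifts when $n\leq8$, which proves d) and the first case of c).

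Rationally, $\Omega(G/\Top)$ is a product of spaces $K({\bf Q},4i-1)$ with $i\geq1$. By \ref{conn}, $B$ has no rational cohomology in degrees $1,\ldots,n$. Hence $t^*\kappa$ has finite order, and so has the surgery obstruction of $W$. If the Wall group is torsion free, this obstruction is zero and $W$ itself can be turned into an $s$-cobordism. This proves the second case of c).\fin

\pfof{\ref{coro}}
a) The assertion on the mapping torus is \ref{main}.b, and the assertion for $n\leq8$ is \ref{main}.c. By \ref{main}.b we can view $L$ as a smoothing of the PL mapping torus. The product theorem of smoothing theory \cite{HiM} makes one fiber a smooth hypersurface, after an isotopy. Cutting along it gives a smoothing of $F\times[0,1]$, which is a smooth product by the same theory. So $L$ fibers smoothly, with fiber a smoothing of $F$.

\smallskip
b) The Wall group is $L_{n+1}(\Z)\oplus L_n(\Z)$ \cite{Wall}. For $n\equiv0,3\bmod4$ it is isomorphic to $\Z$, so \ref{main}.c applies.

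\smallskip
c) The group $L_{n+1}(\Z)$ is torsion free unless $n\equiv1\bmod4$. In that case it is $\Z/2$, and its generator acts on smooth structures by connected sum with the Kervaire sphere. We conclude by \ref{main}.c and \ref{main}.a.

\smallskip
d) A symplectomorphism $T^*M'\to T^*M$ sends the zero section to a Lagrangian submanifold $L\approx M'$ for which $p^*:H^1(M;\R)\to H^1(L;\R)$ is bijective. Translating $L$ by a suitable closed one-form on $M$ makes it exact, and \ref{main}.b applies.\fin

\begin{thebibliography}{99}
\small

\bibitem{Ab1} M.~Abouzaid, {\it Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).

\bibitem{Ab2} M.~Abouzaid, {\it Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem{AACK} M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte, T.~Kragh, {\it Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

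\bibitem{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou, T.~Kragh, {\it Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem{AK} M.~Abouzaid, T.~Kragh, {\it Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem{Ad} J.~F.~Adams, {\it On the groups $J(X)$, IV}, Topology 5 (1966).

\bibitem{AG} D.~\'Alvarez-Gavela, {\it Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

\bibitem{Bo} M.~B\"okstedt, {\it The rational homotopy type of $\Omega{\rm Wh}^{\rm Diff}(*)$}, in Lecture Notes in Math. 1051 (1984).

\bibitem{BHM} M.~B\"okstedt, W.~C.~Hsiang, I.~Madsen, {\it The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).

\bibitem{BW} M.~B\"okstedt, F.~Waldhausen, {\it The map $BSG\to A(*)\to QS^0$}, in Ann. of Math. Studies 113 (1987).

\bibitem{Ca} G.~Carlsson, {\it Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

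\bibitem{Da} M.~Damian, {\it Constraints on exact Lagrangians in cotangent bundles of manifolds fibered over the circle}, Comment. Math. Helv. 84 (2009), arXiv:0710.0511.

\bibitem{EKS} T.~Ekholm, T.~Kragh, I.~Smith, {\it Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).

\bibitem{Fa} F.~T.~Farrell, {\it The obstruction to fibering a manifold over a circle}, Indiana Univ. Math. J. 21 (1971).

\bibitem{FR} D.~Fuchs, D.~Rutherford, {\it Generating families and Legendrian contact homology in the standard contact space}, J. Topol. 4 (2011).

\bibitem{HM} L.~Hesselholt, I.~Madsen, {\it On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).

\bibitem{HiM} M.~Hirsch, B.~Mazur, {\it Smoothings of piecewise linear manifolds}, Ann. of Math. Studies 80 (1974).

\bibitem{HS} L.~Hodgkin, V.~Snaith, {\it The $K$-theory of some more well-known spaces}, Illinois J. Math. 22 (1978).

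\bibitem{KS} R.~Kirby, L.~Siebenmann, {\it Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88 (1977).

\bibitem{Kr} T.~Kragh, {\it Parametrized ring-spectra and the nearby Lagrangian conjecture}, Geom. Topol. 17 (2013).

\bibitem{LM} G.~Laures, J.~McClure, {\it Multiplicative properties of Quinn spectra}, Forum Math. 26 (2014).

\bibitem{May} J.~P.~May, {\it $E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577 (1977).

\bibitem{MSZ} J.~P.~May, V.~Snaith, P.~Zelewski, {\it A further generalization of the Segal conjecture}, Quart. J. Math. 40 (1989).

\bibitem{Ol} R.~Oliver, {\it Whitehead groups of finite groups}, Cambridge Univ. Press (1988).

\bibitem{OAI} OpenAI, {\it A counterexample to the nearby Lagrangian conjecture}, preprint (2026), github.com/openai/math.

\bibitem{PS} N.~Porcelli, I.~Smith, {\it Bordism from quasi-isomorphisms} and {\it Open-closed maps and spectral local systems}, preprints (2025).

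\bibitem{Qu} D.~Quillen, {\it The Adams conjecture}, Topology 10 (1971).

\bibitem{Ra1} A.~Ranicki, {\it The algebraic theory of surgery I, II}, Proc. London Math. Soc. 40 (1980).

\bibitem{Ra2} A.~Ranicki, {\it Algebraic $L$-theory and topological manifolds}, Cambridge Univ. Press (1992).

\bibitem{Ro1} J.~Rognes, {\it Two-primary algebraic $K$-theory of pointed spaces}, Topology 41 (2002).

\bibitem{Ro2} J.~Rognes, {\it The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. 7 (2003).

\bibitem{Sch} C.~Schlichtkrull, {\it Units of ring spectra and their traces in algebraic $K$-theory}, Geom. Topol. 8 (2004).

\bibitem{Wa} F.~Waldhausen, {\it Algebraic $K$-theory of spaces, a manifold approach}, in CMS Conf. Proc. 2 (1982).

\bibitem{Wall} C.~T.~C.~Wall, {\it Surgery on compact manifolds}, second edition, Amer. Math. Soc. (1999).

\bibitem{We} M.~Weiss, {\it Visible $L$-theory}, Forum Math. 4 (1992).

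\end{thebibliography}

\end{document}
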